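# The modified KdV and binormal flows at and below the critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grünrock and Vega left open the Cauchy problem for the focusing mKdV equation with $\widehat{u_0}\in L^\infty$, even for small data. We prove that the solution map extends continuously, globally in time, to a critical class containing all small real data of this kind and all of $H^{-1/2}+L^1$. This follows from a geometric theorem with no smallness condition: the mKdV and binormal flows extend continuously to rectifiable curves that do not backtrack. The topology is that of $L^2$ convergence of tangents, half a derivative below scaling. We treat both infinite and closed curves. As an application we prove the Talbot effect for regular polygons predicted by de la Hoz and Vega.

## 1. Introduction

We study real solutions of
$$u_t+u_{xxx}+(u^3)_x=0,\tag{1}$$
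and two flows of unit-speed curves $\gamma$ in $\mathbb R^3$ with tangent $T=\gamma_x$:
$$\gamma_t=T\times T_x\quad(j=2),\qquad\qquad \gamma_t=-T_{xx}-\tfrac32|T_x|^2T\quad(j=3).\tag{2}$$
The first is the binormal, or vortex filament, flow. Its tangent is a Schrödinger map. Hasimoto's transformation turns the two flows into the focusing cubic NLS and complex mKdV equations [16]. For a planar solution with $j=3$, write $T=e^{i\theta}$. Then $u=\theta_x/\sqrt2$ solves (1) [10]. Scaling is critical for $u\in\dot H^{-1/2}$, for $\hat u\in L^\infty$, and for $T\in\dot H^{1/2}$.

### Previous results

Grünrock and Vega [11] proved local well-posedness of (1) for $\langle\xi\rangle^s\widehat{u_0}\in L^{r'}$, where $1<r\le2$ and $s\ge\frac12-\frac1{2r}$. They posed the endpoint $\widehat{u_0}\in L^\infty$ as an open problem. Harrop-Griffiths, Killip and Vişan [13] proved global well-posedness in $H^s(\mathbb R)$ for every $s>-\frac12$, which is sharp on that scale.

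At critical regularity the known results concern self-similar solutions [18] and structured classes built around them [4, 5]. Correia and Côte [4] also treat $\langle\xi\rangle^\mu\widehat{u_0}\in L^\infty$ for $\mu>0$, and describe $\mu=0$ as currently out of reach.

For the binormal flow, Hasimoto's transformation handles $T_x\in L^2(\mathbb R)$ [3]. Special rougher classes, including certain infinite polygonal lines, are treated in [1, 2]. For closed rectifiable curves, Jerrard and Smets [14] constructed weak solutions. They proved uniqueness, and $L^2$ stability modulo shifts of the parameter, when one of the solutions is smooth. De la Hoz and Vega [6] computed the evolution of a regular polygon at rational times, assuming uniqueness.

### New results

Let $\hat u(\xi)=\int e^{-ix\xi}u\,dx$. For $0<h_0<\infty$ put
$$\|u\|_{h_0}=\sup_{0<h\le h_0}h^{-1/2}\|1_{[0,h]}*u\|_{L^2}.$$
This is an equivalent norm on $B^{-1/2}_{2,\infty}$. Plancherel's theorem gives $\|u\|_{h_0}\le\|\hat u\|_{L^\infty}$.

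**Theorem A (critical mKdV).** There are absolute constants $\varepsilon_0,C>0$ with the following property. Let $h_0>0$, and give $\mathcal B=\{u_0\text{ real}:\|u_0\|_{h_0}\le\varepsilon_0\}$ the $H^{-1}$ topology. The solution map of (1) extends uniquely from Schwartz data to a continuous map $\mathbb R\times\mathcal B\to H^s(\mathbb R)$, for every $s<-\frac12$. Moreover
$$\sup_{t\in\mathbb R}\|u(t)\|_{h_0}\le C\|u_0\|_{h_0}.$$

As $h_0\to0$, the norm $\|u\|_{h_0}$ tends to $0$ if $u\in H^{-1/2}$. If $u$ is a finite measure, it tends to the $\ell^2$ norm of the atoms. So Theorem A covers any sum of a datum with small bounded Fourier transform, an arbitrary element of $H^{-1/2}$, and an arbitrary finite non-atomic measure.

Some smallness is necessary. The solitons $\sqrt2c\operatorname{sech}(c(x-c^2t))$ converge in $H^{-1}$ at $t=0$ as $c\to\infty$, and at no other time. The corresponding curves, however, do converge: they are straight lines with a shrinking loop. This suggests taking the curve as the unknown.

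Following Hambly and Lyons [12], call an arc $\gamma|_{[x,y]}$, $x<y$, *tree-like* if it equals $g\circ p$, where $p$ is a Lipschitz loop in an $\mathbb R$-tree and $g$ is Lipschitz. Such an arc exactly retraces itself. A unit-speed curve is **reduced** if it has no tree-like subarc. Every locally injective unit-speed curve is reduced (see §2).

Let $\mathcal M$ be the set of reduced unit-speed curves $\gamma:\mathbb R\to\mathbb R^3$ with $T_x\in H^{-1}$. Convergence in $\mathcal M$ means locally uniform convergence of $\gamma$ together with $H^{-1}$ convergence of $T_x$.

**Theorem B (infinite curves).** Each flow (2) extends uniquely, from curves with Schwartz $T_x$, to a jointly continuous flow $\Phi:\mathbb R\times\mathcal M\to\mathcal M$.

In particular, (1) has a canonical geometric solution for every $u_0\in H^{-1}$ whose curve is reduced. This includes data with $\widehat{u_0}\in L^\infty$ of any size.

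Let $\mathcal C$ be the set of reduced, $1$-periodic, unit-speed curves. We identify curves that differ by a shift of the parameter, and set
$$\operatorname{dist}(\gamma,\tilde\gamma)=\inf_c\|\gamma(\cdot+c)-\tilde\gamma\|_{H^1(\mathbb R/\mathbb Z)}.$$
The space $\mathcal C$ contains every rectifiable Jordan curve of length one.

**Theorem C (closed curves).** The binormal flow extends uniquely from smooth curves to a jointly continuous flow $\Phi:\mathbb R\times\mathcal C\to\mathcal C$. The same holds for the flow $j=3$ on the curves of $\mathcal C$ lying in a given plane.

For the binormal flow, the quotient by shifts is necessary [14]. Backtracking cannot be allowed in general either (Remark 8).

**Theorem D (Talbot effect).** Let $\gamma_0$ be the planar regular $m$-gon of length one, $m\ge3$. Let $t=p/(4\pi m^2q)$, where $p,q$ are coprime positive integers. Under the binormal flow, $\Phi_t\gamma_0$ is a space polygon with exactly $mq$ equal sides. All its turning angles equal the number $\alpha\in(0,\pi)$ defined by
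$$\cos(\alpha/2)=\cos^{1/q}(\pi/m).$$

After rescaling, these are the number of sides and the angle found in [6]. By Theorem C, every smooth approximation of the polygon in $\mathcal C$ converges to this evolution.

As in [13, 15], a solution here is the unique limit of smooth solutions. In Theorem A we do not claim that $\hat u(t)$ stays bounded or that $u^3$ is locally integrable. The proofs use the focusing sign.

We take as known the classical global theory of (2) for Schwartz $T_x$ and for smooth closed curves, and the associated Lax pairs and Jost solutions [3, 9, 16, 20].

Theorem B adapts the Liouville uniqueness argument for Riemann–Hilbert problems. Theorem C uses a discrete version of the commuting flows method of Killip and Vişan [15]. The approximate flow is an iterated Bäcklund transformation, an idea used for discretization in [19]. Errors are measured by an extension of the weak formulation in [14]. The use of Galilean symmetry in Theorem D comes from [6].

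## 2. Transfer matrices and reduced curves

Write $\underline v=v\cdot\sigma$, where $\sigma$ denotes the Pauli matrices. Thus $\underline v\,\underline w=v\cdot w+i\,\underline{v\times w}$. Put $\Pi_v=\frac12(I+\underline v)$. Matrix norms are operator norms, and $\mathbb H$ is the upper half-plane.

The Lax pair for (2) is
$$\psi_x=\tfrac{i\lambda}2\underline T\psi,\qquad \psi_t=\tfrac{i\lambda}2\underline W\psi,\tag{3}$$
where
$$W=\lambda T+T\times T_x\quad(j=2),\qquad W=\lambda^2T+\lambda T\times T_x-T_{xx}-\tfrac32|T_x|^2T\quad(j=3).$$
The compatibility condition is $T_t=W_x+\lambda T\times W$, and $W|_{\lambda=0}=\gamma_t$.

For any $1$-Lipschitz curve, let $\Psi(y,x;\lambda)$ be the transfer matrix from $x$ to $y$ of the first equation. It is entire in $\lambda$, has determinant one, and is unitary for real $\lambda$. It satisfies
$$\log|\Psi(y,x;\lambda)|\le\frac{|\operatorname{Im}\lambda|}2\Big|\int_x^y|T|\Big|,\qquad \Psi=I+\tfrac{i\lambda}2\,\underline{\gamma(y)-\gamma(x)}+O(\lambda^2).\tag{4}$$
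By Arzelà–Ascoli, it is continuous under locally uniform convergence of $1$-Lipschitz curves.

Suppose $|T|=1$, and let $\psi\ne0$ be a solution at $\lambda=\xi+i\eta$. Its *direction* is the unit vector $N$ with $\Pi_N\psi=\psi$. Put $T^\perp=T-(T\cdot N)N$. Differentiating $\psi\psi^*$ gives
$$\partial_x\log|\psi|^2=-\eta\,T\cdot N,\qquad N_x=\xi\,N\times T-\eta\,T^\perp,\qquad |N_x|\le|\lambda||T-N|.\tag{5}$$

For a holomorphic scalar, vector or matrix function $f$ on $\mathbb H$ with $|f|\le1$, set
$$\nu(f)=\inf_{\lambda\in\mathbb H}\frac{-\log|f(\lambda)|}{\operatorname{Im}\lambda}\in[0,\infty].$$
The following facts are classical.

**Lemma 1.**

(a) Given finitely many such $f$, there is a sequence $\lambda\to\infty$ in the sector $\frac\pi6\le\arg\lambda\le\frac\pi3$ along which $-\log|f(\lambda)|/\operatorname{Im}\lambda\to\nu(f)$ for each of them.

(b) Let $a$ be scalar with $\nu(a)=0$. Let $g$ be holomorphic on $\mathbb H$, with $ag$ bounded and $\limsup|g|\le1$ at each real point. Then $|g|\le1$.

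(c) If $a$ is scalar and $\nu(a)=0$, then $\limsup_{\eta\to\infty}\eta^{-1}\log|a(i\eta)|=0$.

*Proof.* In the half-disc of radius $R$, harmonic measure on the arc, seen from a point with $|\lambda|\le R/2$, is comparable to $R^{-1}\operatorname{Im}\lambda\,\sin\phi\,d\phi$. If $f\not\equiv0$, the function $U=-\log|f|-\nu(f)\operatorname{Im}\lambda$ is nonnegative and superharmonic. Hence
$$\limsup_{R\to\infty}\frac1R\int_0^\pi U(Re^{i\phi})\sin\phi\,d\phi\lesssim\inf_{\mathbb H}\frac{U(\lambda)}{\operatorname{Im}\lambda}=0.$$
This proves (a). For (b), the same harmonic measure gives
$$\log^+|g(\lambda)|\lesssim\frac{\operatorname{Im}\lambda}R\int_0^\pi\big(C-\log|a(Re^{i\phi})|\big)\sin\phi\,d\phi\longrightarrow0.$$
If (c) failed, $e^{-ic\lambda}a$ would be bounded on the imaginary axis for some $c>0$. The Phragmén–Lindelöf theorem, in the two quadrants and then in $\mathbb H$, would give $\nu(a)\ge c$. ∎

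For $x<y$ define
$$\Theta_{[x,y]}=e^{i\lambda(y-x)/2}\Psi(y,x;\lambda),\qquad d(I)=\nu(\Theta_I).$$
On $\mathbb H$ these matrices are contractions, and $\det\Theta_I=e^{i\lambda|I|}$. They multiply under concatenation of intervals. In §3 we extend the notation, with the same contraction and multiplication properties, to left half-lines (columns), right half-lines (rows) and $\mathbb R$ (a scalar). The next lemma covers those cases too.

**Lemma 2 (gluing).** If $I\cap J$ is bounded and $d(I)+d(J)<|I\cap J|$, then $d(I\cup J)\le d(I)+d(J)$.

*Proof.* We may assume $\Theta_I=BC$, $\Theta_J=AB$ and $\Theta_{I\cup J}=ABC$, where $B=\Theta_{I\cap J}$. For rows $a,a'$ and columns $c,c'$,
$$(aBc')(a'Bc)=(aBc)(a'Bc')-\det B\,\det\tbinom{a}{a'}\det(c,c').$$
Therefore $|AB|\,|BC|\le|ABC|+|\det B|$. Now apply Lemma 1(a). ∎

**Lemma 3.** A unit-speed curve is reduced if and only if $d(I)=0$ for every compact interval $I$. Two reduced arcs of length one with the same transfer matrix differ by a translation.

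*Proof.* Put
$$\rho(x,y)=\sup_{\lambda\in\mathbb H}\frac{2\log|\Psi(y,x;\lambda)|}{\operatorname{Im}\lambda},$$
so that $\rho(x,y)=y-x-2d([x,y])$ for $x<y$. Letting $\lambda=i\eta\to0$ in (4) gives
$$|\gamma(x)-\gamma(y)|\le\rho(x,y)\le|x-y|.\tag{6}$$

The number $2\log|\Psi(y,x;\lambda)|$ is the distance between the cosets of $\Psi(0,x;\lambda)$ and $\Psi(0,y;\lambda)$ in hyperbolic space $SL_2(\mathbb C)/SU(2)$. That space satisfies Gromov's four-point inequality with a fixed additive constant. By Lemma 1(a), the pseudometric $\rho$ satisfies it with constant zero.

A connected $0$-hyperbolic metric space is an $\mathbb R$-tree [8, Chapter 3]. So the quotient map $p$ for $\rho$ is a $1$-Lipschitz path in an $\mathbb R$-tree. By (6), $\gamma=g\circ p$ with $g$ $1$-Lipschitz.

If $\gamma$ is reduced, then $p$ is injective. Thus $p$ runs monotonically along a geodesic, and $\rho$ is additive. Summing (6) over partitions gives $\rho(x,y)=|x-y|$. Conversely, all iterated integrals of a tree-like arc vanish [12], so $\Psi\equiv I$ and $\rho=0$ for such an arc.

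For the last assertion, follow the first arc by a translate of the reverse of the second. The resulting path on $[0,2]$ has $p(0)=p(2)$. Both halves of $p$ are unit-speed geodesics with the same endpoints. Hence $p(x)=p(2-x)$, and (6) applies. ∎

By Lemmas 2 and 3, being reduced is a local property. In particular, locally injective curves are reduced. Lemma 3 is closely related to the problem of recovering length from the signature by hyperbolic development; see [12, 17].

## 3. Proof of Theorem B

### The topology

Fix a smooth probability density $\chi$ supported in $[-1,1]$, and put
$$\bar T=\chi*T,\qquad e_T=|T-\bar T|^2+|\bar T_x|^2.$$
By Plancherel, $\int e_T\simeq\|T_x\|_{H^{-1}}^2$, and the same holds for differences of tangents.

Weak convergence of unit vector fields to a unit vector field is strong in $L^2_{\rm loc}$. Consequently $\gamma_n\to\gamma$ in $\mathcal M$ if and only if the convergence is locally uniform and
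$$\lim_{R\to\infty}\limsup_n\int_{|x|>R}e_{T_n}=0.\tag{7}$$

Let $\mathcal S$ be the set of unit-speed curves with Schwartz $T_x$. It is dense in $\mathcal M$. Indeed, for large $R$, the tangent is $L^2$-close to a constant unit vector on each interval $[\pm R-3,\pm R+3]$. Replace $T$ by these constants outside $[-R,R]$. Then approximate it inside, in $L^2$, by a smooth sphere-valued map.

### Jost solutions

For a solution in $\mathcal S$, the limits $T(t,\pm\infty)$ do not depend on $t$. Choose unit vectors $v_\pm\in\mathbb C^2$ with $\underline T(\pm\infty)v_\pm=\pm v_\pm$. For $\lambda\in\mathbb H$, the system (3) has solutions
$$e^{\pm i\vartheta}f_\pm,\qquad \vartheta=\tfrac12(\lambda x+\lambda^jt),\qquad f_\pm\to v_\pm\text{ as }x\to\pm\infty,$$
which are holomorphic in $\lambda$. Let $F=(f_+,f_-)$. The Wronskian $a(\lambda)=\det F$ is independent of $t$ and $x$.

If $N$ is the direction of $f_+$ and $\eta=\operatorname{Im}\lambda$, then
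$$\partial_xf_+=-i\lambda\Pi_{-T}f_+,\qquad\partial_x|f_+|^2=2\eta|\Pi_{-T}f_+|^2,\qquad\partial_x\log|f_+|=\tfrac\eta4|T-N|^2.\tag{8}$$
Symmetric statements hold for $f_-$, here and below. In particular $|f_\pm|\le1$ and $|a|\le1$.

**Lemma 4.** For curves in $\mathcal S$, $\;1-|f_+(x,\lambda)|^2\le C_\lambda\int_x^\infty e_T$.

*Proof.* Put $Q=\Pi_{-\bar T}$ and $w=Qf_+$. Then
$$w_x+i\lambda w=Q_xf_++i\lambda(Q-\Pi_{-T})\Pi_Tf_+=:g,\qquad |g|^2\le C_\lambda e_T.$$
Since $w$ is bounded, $w(x)=-\int_x^\infty e^{i\lambda(y-x)}g(y)\,dy$. Young's inequality gives $\int_x^\infty|w|^2\le C_\lambda\int_x^\infty e_T$. Also $|\Pi_{-T}f_+-w|^2\le e_T$. Now integrate the second identity in (8). ∎

### Convergence

Let $\gamma_n(t)$ be solutions in $\mathcal S$ with $\gamma_n(0)\to\gamma^0$ in $\mathcal M$, and let $t_n\to t$. We show that $\gamma_n(t_n)$ converges in $\mathcal M$ to a limit depending only on $(t,\gamma^0)$. By density and a diagonal argument, this gives the continuous extension, and the group law passes to the limit. Since we identify the limit, we may pass freely to subsequences.

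**Step 1: the initial Jost solutions.** By Montel's theorem and the differential equation, $F_n(0,x,\cdot)$ converges to some $F^0(x)=(f^0_+,f^0_-)$. Hence $a_n\to a=\det F^0$. By Lemma 4 and (7),
$$|f^0_\pm(x,\lambda)|\to1\quad\text{as }x\to\pm\infty.\tag{9}$$

Two solutions decaying at the same end have zero Wronskian. So (9) determines $f_\pm^0$ up to a holomorphic factor of modulus one, that is, a constant. Adjusting the phases of $v_{\pm,n}$, we may assume that $F^0$ is the same for all approximating sequences.

For $\gamma^0$ define
$$\Theta_{(-\infty,x]}=f_-^0(x),\qquad\Theta_{[x,\infty)}=\det(f_+^0(x),\cdot),\qquad\Theta_{\mathbb R}=a.$$
By (9) at $\lambda=i$, both $d((-\infty,-R])$ and $d([R,\infty))$ tend to zero as $R\to\infty$. By Lemma 3, $d([-R-1,R+1])=0$. Two applications of Lemma 2 give
$$\nu(a)=0.\tag{10}$$
In particular $a\not\equiv0$.

**Step 2: compactness in the time direction.** Let $G_n(\lambda)$ be the transfer matrix of (3) from $(t,x)=(0,0)$ to $(t_n,0)$. It is entire, and lies in $SU(2)$ for real $\lambda$. Hence $|G_n(\bar\lambda)|=|G_n(\lambda)|$. On $\mathbb H$ we have $G_nF_n(0,0)=F_n(t_n,0)e^{i\lambda^jt_n\sigma_3/2}$, so
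$$0\le\log|G_n|\le\log2+|t_n||\lambda|^j-\log|a_n|.$$

Given $R$, choose $\lambda_0$ with $\operatorname{Im}\lambda_0>2R$ and $a(\lambda_0)\ne0$. The function $-\log|a_n|$ is nonnegative and superharmonic. Poisson's inequality gives
$$\sup_{0<\eta<R}\int_{-R}^R-\log|a_n(\xi+i\eta)|\,d\xi\le-C_{R,\lambda_0}\log|a_n(\lambda_0)|=O(1).$$
Thus the subharmonic functions $\log|G_n|$ are bounded in $L^1_{\rm loc}(\mathbb C)$, and so are locally uniformly bounded. We may assume $G_n\to G$ locally uniformly on $\mathbb C$.

Since $G_n'(0)=\frac i2\,\underline{\gamma_n(t_n,0)-\gamma_n(0,0)}$, the points $\gamma_n(t_n,0)$ converge. We may therefore assume that $\gamma_n(t_n)$ converges locally uniformly to a $1$-Lipschitz curve $\gamma$. We may also assume $F_n(t_n,x)\to F(x)=(f_+,f_-)$.

Let $\Psi$ belong to $\gamma$, and put $\mathbf G(x)=\Psi(x,0)G$. Then
$$\mathbf G(x)F^0(0)=F(x)e^{i\vartheta\sigma_3},\qquad\mathbf G(x)=I+\tfrac{i\lambda}2\,\underline{\gamma(x)-\gamma^0(0)}+O(\lambda^2).\tag{11}$$

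**Step 3: uniqueness.** Let $\tilde\gamma$ be another such limit. By (11), the entire function $E=\mathbf G(x)\tilde{\mathbf G}(x)^{-1}$ satisfies
$$aE=F(x)\operatorname{adj}\tilde F(x)\quad\text{on }\mathbb H.$$
The oscillatory factor has cancelled, and the right side is bounded. Since $E$ is unitary on $\mathbb R$, (10) and Lemma 1(b) give $|E|\le1$ on $\mathbb H$. By symmetry this holds on $\mathbb C$. Liouville's theorem gives $E\equiv I$, and (11) gives $\gamma=\tilde\gamma$.

**Step 4: no loss of length.** For $x<y$,
$$|a|=|\det(f_+(y),\Theta_{[x,y]}f_-(x))|\le|\Theta_{[x,y]}|.$$
Hence $d([x,y])=0$ for $\gamma$. By (4) this forces $|T|=1$ almost everywhere. By Lemma 3, $\gamma$ is reduced.

**Step 5: no loss at infinity.** Suppose $a(\lambda)\ne0$. Since $|a|\le|f_+|\le1$, (8) gives $T-N(\cdot,\lambda)\in L^2$. Then (5) gives $N_x\in L^2$. In particular $T_x\in H^{-1}$.

For two such values $\lambda,\lambda'$, the difference $N(\cdot,\lambda)-N(\cdot,\lambda')$ lies in $H^1$, so it vanishes at infinity. Therefore, along a suitable sequence $y\to+\infty$,
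$$f_+(y,\lambda)\to b(\lambda)v,\qquad e^{i\lambda y/2}\Psi(0,y;\lambda)\to\Theta_\infty(\lambda).$$
Here $v$ is a constant unit vector, $b$ is holomorphic, and $|\Theta_\infty|\le1$. By monotonicity, $|b|=\lim_{y\to\infty}|f_+(y)|\ge|a|$. Also $f_+(0)=b\,\Theta_\infty v$.

Fix $R$. By (11), $f^0_+(R)=Hf_+(0)$, where $H$ is entire and unitary on $\mathbb R$. Put $g=H\Theta_\infty v$. Then $\limsup|g|\le1$ at real points, and $|ag|\le|bg|=|f_+^0(R)|\le1$. Lemma 1(b) gives $|g|\le1$, so $|b|\ge|f^0_+(R)|$. Letting $R\to\infty$ and using (9), we obtain $|b|=1$.

Now fix $\lambda$. By (5) and (8),
$$\int_{y+1}^\infty e_{T_n(t_n)}\lesssim\int_y^\infty\big(|T_n-N_n|^2+|\partial_xN_n|^2\big)\le-C_\lambda\log|f_{+,n}(t_n,y,\lambda)|.$$
The right side tends to zero as $n\to\infty$ and then $y\to\infty$. The left tail is handled with $f_-$. Thus (7) holds, and $\gamma_n(t_n)\to\gamma$ in $\mathcal M$. ∎

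## 4. Proof of Theorem A

Given a real $u\in H^{-1}$, let $\theta$ be the primitive of $\sqrt2u$ with $\bar\theta(0)=0$, where $\bar\theta=\chi*\theta$. Put $\gamma(x)=\int_0^xe^{i\theta}$. Both $\bar\theta_x$ and $\theta-\bar\theta$ depend continuously on $u$ in $L^2$. The decomposition
$$T=e^{i\bar\theta}+e^{i\bar\theta}\big(e^{i(\theta-\bar\theta)}-1\big)$$
then shows that $u\mapsto\gamma$ is continuous for the topology of $\mathcal M$.

Write $[T]=\sup_{0<h\le h_0}h^{-1/2}\|T(\cdot+h)-T\|_2$. Then $[T]\le\sqrt2\|u\|_{h_0}$. For $|I|\le h_0$,
$$1-\Big|\frac1{|I|}\int_IT\Big|^2=\frac1{2|I|^2}\iint_{I\times I}|T(x)-T(y)|^2\,dx\,dy\le\|u\|_{h_0}^2.$$
So $\gamma$ is locally injective if $\|u\|_{h_0}<1$. Thus $\mathcal B$ maps continuously into $\mathcal M$.

**An a priori bound.** Let $u$ be a Schwartz solution, with $\varepsilon=\|u(0)\|_{h_0}$ small. By (8), $\Pi_{-T}f_+\in L^2$. Evaluating the Wronskian as $x\to-\infty$ therefore gives $|a|=\lim_{x\to-\infty}|f_+|$.

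Apply Lemma 4 to $x\mapsto T(0,hx)$ at $\lambda=i$. This yields $1-|a(i/h)|^2\lesssim\varepsilon^2$ for $h\le h_0$. Since $a$ is conserved, (8) and (5) give, at every time,
$$\|T-N(\cdot,i/h)\|_2^2=-4h\log|a(i/h)|\lesssim\varepsilon^2h,\qquad\|N_x\|_2^2\lesssim\varepsilon^2/h.$$
Hence $[T(t)]\lesssim\varepsilon$ for all $t$.

**Recovering $u$.** Let $T_h=h^{-1}\chi(\cdot/h)*T$, regarded as a complex function. For $h\le h_0$,
$$\|T-T_h\|_2\lesssim\varepsilon h^{1/2},\qquad\|\partial_xT_h\|_2\lesssim\varepsilon h^{-1/2}.$$
The inequality $\|f\|_\infty^2\le\|f\|_2\|f_x\|_2$ shows that $1-|T_h|$ and $T_h-T_{h/2}$ are $O(\varepsilon)$ in $L^\infty$. We may thus define
$$\kappa_h=\operatorname{Im}\frac{\partial_xT_h}{T_h},\qquad r_h=\sum_{n\ge0}\operatorname{Arg}\frac{T_{2^{-n-1}h}}{T_{2^{-n}h}}.$$
Telescoping gives
$$\sqrt2u=\kappa_h+\partial_xr_h,\qquad\|\kappa_h\|_2\lesssim\varepsilon h^{-1/2},\qquad\|r_h\|_2\lesssim\varepsilon h^{1/2}.\tag{12}$$
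Convolving with $1_{[0,h]}$ proves $\|u(t)\|_{h_0}\lesssim\varepsilon$.

**Convergence.** Every $u_0\in\mathcal B$ is an $H^{-1}$ limit of Schwartz functions of no larger norm $\|\cdot\|_{h_0}$. To see this, mollify, cut off, and multiply by a constant close to one.

Let Schwartz data $u_n(0)\in\mathcal B$ converge to $u_0$, and let $t_n\to t$. By Theorem B the curves $\gamma_n(t_n)$ converge in $\mathcal M$. For fixed $h$, the functions $\partial_xT_{n,h}$ converge in $L^2$, and $1/T_{n,h}$ converges boundedly and pointwise. So $\kappa_{n,h}$ converges in $L^2$.

By (12), $u_n(t_n)$ is Cauchy in $H^{-1}$. It is bounded in $B^{-1/2}_{2,\infty}$, so it converges in $H^s$ for every $s<-\frac12$. This gives the continuous extension. The a priori bound passes to the limit. ∎

## 5. Proof of Theorem C

### Bäcklund transformations

For a closed unit-speed curve, write the monodromy as
$$M(x,\lambda)=\Psi(x+1,x;\lambda)=\Delta(\lambda)I+i\underline{P}(x,\lambda).$$
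For real $\lambda$, the vector $P$ is real and $|P|\le1$. We have $P_x=-\lambda T\times P$. Along smooth solutions, $P_t=-\lambda W\times P$ and $\Delta$ is conserved.

Put $f=e^{i\lambda/2}\Delta$. Then $|f|\le|\Theta_{[x,x+1]}|$, and the Cayley–Hamilton theorem gives $\Theta_{[0,2]}=2f\Theta_{[0,1]}-e^{i\lambda}I$. By Lemmas 1–3,
$$\gamma\text{ is reduced}\iff\nu(e^{i\lambda/2}\Delta)=0.\tag{13}$$

Let $k=\xi+i\eta=|k|e^{i\phi}\in\mathbb H$. The eigenvalues of $M(x,k)$ have moduli $e^{\pm L}$, where $L\ge0$ depends only on $\Delta(k)$ and $L\ge\log|\Delta(k)|$. Suppose $L>0$. Let $N$ be the direction of the decaying Floquet solution; it is periodic. Integrating (5) gives the key identity
$$\|T-N\|_{L^2(\mathbb R/\mathbb Z)}^2=2-4L/\eta=:\varepsilon_k^2.\tag{14}$$
In particular, $\varepsilon_k$ depends only on $k$ and $\Delta(k)$.

Define
$$B_k\gamma=\gamma+\ell N,\qquad\ell=2\eta/|k|^2,$$
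and write $J=N\times\,$. By (5),
$$N_x=|k|Je^{\phi J}T^\perp,\qquad\tilde T:=T+\ell N_x=e^{2\phi J}T.\tag{15}$$
So $B_k\gamma$ is a closed unit-speed curve. The map $B_k$ is $H^1$-continuous where $L>0$. It preserves smoothness, and commutes with shifts and rigid motions.

If $k\in i\mathbb R$, then $B_k$ preserves curves in a given plane. Indeed, for the $(e_1,e_3)$-plane the spectral problem is real, and so is its decaying solution.

The next lemma is classical; compare [19, 21].

**Lemma 5.** The map $B_k$ preserves $\Delta$. It commutes with $B_{k'}$ and with the smooth flows (2).

*Proof.* Put
$$D=(1-\lambda/k)\Pi_N+(1-\lambda/\bar k)\Pi_{-N}=I-\lambda|k|^{-1}e^{-i\phi\underline N}.$$
The two expressions for $\tilde T$ in (15) are the coefficients of $\lambda$ and $\lambda^2$ in the identity
$$D_x+\tfrac{i\lambda}2D\underline T=\tfrac{i\lambda}2\underline{\tilde T}D.$$
Thus the new monodromy is $DMD^{-1}$.

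For $k\ne k'$, the two orders of composition give two quadratic matrix polynomials. Both equal $I$ at $0$ and have invertible leading coefficients. They have the same determinant, with simple zeros at $k,k',\bar k,\bar k'$. Their kernels at these zeros are the same Floquet lines. Their quotient is therefore entire and bounded, hence equal to $I$. Comparing linear coefficients gives $B_kB_{k'}=B_{k'}B_k$.

Along a smooth solution, $N$ is the direction of a joint solution $\psi$ of (3) at $\lambda=k$. Define $\tilde W$ by
$$\tfrac{i\lambda}2\underline{\tilde W}=\big(D_t+\tfrac{i\lambda}2D\underline W\big)D^{-1}.$$
The right side is traceless because $\det D$ is independent of $t$. Differentiating $D(k)\psi=0$ and $D(\bar k)\sigma_2\bar\psi=0$ in $t$ shows that it has no poles.

So $\tilde W$ is a polynomial, with leading term $\lambda^{j-1}\tilde T$ and constant term $(B_k\gamma)_t$. It satisfies the compatibility condition with $\tilde T$. As $\lambda\to\infty$,
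$$\tilde W\cdot\tilde W=W\cdot W+O(\lambda^{j-2})=\lambda^{2j-2}+O(\lambda^{j-2}).$$
Compatibility determines the normal part of each coefficient recursively, and this last relation determines the tangential part. Hence $\tilde W$ is given by the formula for $W$ with $\tilde T$ in place of $T$. Thus $B_k\gamma$ solves (2). ∎

For real $\lambda$, conjugation by $D$ sends $P$ to $e^{-\beta J}P$, where $e^{i\beta}=(1-\lambda/k)/(1-\lambda/\bar k)$. From now on we restrict $k$, and define a time step $\tau$, as follows:
$$j=2:\quad\tfrac\pi6\le\phi\le\tfrac\pi3,\quad\tau=2\xi\eta/|k|^4;\qquad\qquad j=3:\quad\phi=\tfrac\pi2,\quad\tau=-\ell^3/12.$$
Then $\ell\simeq|k|^{-1}$ and $|\tau|\simeq\ell^j$. For fixed $\lambda$ and large $|k|$,
$$\beta=\ell\lambda+\tau\lambda^j+O(\ell^{j+1}).$$
By (13), (14) and Lemma 1, each reduced curve has a sequence of such $k\to\infty$ along which $\varepsilon_k\to0$. When $j=3$, all curves below lie in a fixed plane with unit normal $e$.

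### One Bäcklund step approximates the flow

Choose finitely many rational numbers $\lambda_i$, and lift the curve to
$$Y(x)=\big(\gamma(x),(M(x,\lambda_i))_i\big),$$
regarding each $M$ as the point $(\Delta,P)\in\mathbb R^4$. A *test functional* is
$$\mathcal F(\gamma)=\int_0^1X(Y)\cdot T\,dx,$$
where $X$ is smooth, compactly supported and $\mathbb R^3$-valued.

**Lemma 6.** For each test functional $\mathcal F$ there is a bounded functional $\mathcal G$, Lipschitz for $\operatorname{dist}$, such that for smooth curves and large $|k|$,
$$\frac d{dt}\mathcal F(\Phi_t\gamma)=\mathcal G(\Phi_t\gamma),\qquad|\mathcal F(B_k\gamma)-\mathcal F(\gamma)-\tau\mathcal G(\gamma)|\le C_{\mathcal F}|\tau|(\varepsilon_k+\ell).$$

*Proof.* For $v\in\mathbb R^3$ and $r\ge1$, let $Z^r_v$ be the vector field
$$\dot\gamma=\delta_{r1}v,\qquad\dot P(\lambda_i)=-\lambda_i^r\,v\times P(\lambda_i),\qquad\dot\Delta=0.$$
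Thus $Y_x=Z^1_T$. Let $\Omega=d(X\cdot d\gamma)$. Define the vector function $C(Y)$ by $\Omega(Z^1_v,Z^1_w)=C\cdot(v\times w)$. For any family of loops $Y^s$, the derivative of $\oint X\cdot d\gamma$ is $\int\Omega(\partial_sY^s,\partial_xY^s)\,dx$.

*The flow.* We claim that
$$\frac d{dt}\mathcal F=\int\big[K(Y)\cdot T_x+\Omega(Z^j_T,Z^1_T)\big]dx\tag{16}$$
for a smooth compactly supported $K$.

For $j=2$ we have $Y_t=Z^1_{T\times T_x}+Z^2_T$, and we take $K=C$.

For $j=3$ we have $Y_t=Z^1_{\gamma_t}+Z^2_{T\times T_x}+Z^3_T$ and $\gamma_t\times T=(T\times T_x)_x$. After an integration by parts, the first two terms contribute $\int\Lambda(T,T\times T_x)$, where
$$\Lambda(v,b)=\Omega(Z^2_b,Z^1_v)-(Z^1_vC)\cdot b.$$
A planar unit field $v$ satisfies $v\times v_x=ce$ and $cv=-e\times v_x$ for some scalar function $c$. By bilinearity,
$$\Lambda(v,v\times v_x)=-\Lambda(e\times v_x,e)=:K\cdot v_x.\tag{17}$$
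This proves (16).

In both cases, put
$$\mathcal G=\int\big[\Omega(Z^j_T,Z^1_T)-(Z^1_TK)\cdot T\big]dx.$$
The integrand is quadratic in $T$, with smooth compactly supported coefficients in $Y$. So $\mathcal G$ is bounded and Lipschitz, and it equals the right side of (16).

*The Bäcklund step.* Join the lifts of $\gamma$ and $B_k\gamma$ by
$$\gamma^s=\gamma+s\ell N,\qquad P^s=e^{-s\beta J}P,\qquad0\le s\le1.$$
Then
$$\partial_sY^s=\ell Z^1_N+\tau Z^j_N+O(\ell^{j+1}).$$
Differentiating the rotation gives $\partial_xP^s=-w\times P^s$, where
$$w=\lambda e^{-s\beta J}T+\int_0^{s\beta}e^{-uJ}N_x\,du.\tag{18}$$
Put $\delta=|T-N|$, so that $|JT|+\ell|N_x|\lesssim\delta$. We show that, pointwise in $x$,
$$\int_0^1\Omega(\partial_sY^s,\partial_xY^s)\,ds=\tau\big[K\cdot N_x+\Omega(Z^j_T,Z^1_T)\big]+O\big(\ell^j(\delta+\ell)\big),\tag{19}$$
with the coefficients on the right evaluated at $Y$.

Let $j=2$. By (18), $\partial_xY^s=Z^1_{T+s\ell N_x}+O(\ell\delta)$. Since $N\times(T+s\ell N_x)=O(\delta)$ and $Y^s-Y=O(\ell)$, the integrand in (19) is
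$$\ell\,C(Y)\cdot\big(N\times(T+s\ell N_x)\big)+\tau\Omega(Z^2_T,Z^1_T)+O\big(\ell^2(\delta+\ell)\big).$$
By (15),
$$\ell\,N\times(T+\tfrac\ell2N_x)=\ell\cos\phi\,Je^{\phi J}T^\perp=\tau N_x.$$
Integrating in $s$ gives (19).

Let $j=3$. Now $T^\perp=-\frac\ell2N_x$. Put $b=N\times N_x=O(\delta/\ell)$. Expanding (18) one order further gives
$$\partial_xY^s=Z^1_{T+s\ell N_x}+\tfrac12\ell^2s(1-s)Z^2_b+O(\ell^2\delta).$$
Also $N\times(T+s\ell N_x)=(s-\frac12)\ell b$. Up to $O(\ell^3(\delta+\ell))$, the integrand is therefore
$$\ell^2(s-\tfrac12)\big(C+s\ell Z^1_NC\big)\cdot b+\tfrac12\ell^3s(1-s)\,\Omega(Z^1_N,Z^2_b)+\tau\Omega(Z^3_T,Z^1_T).$$
Its integral in $s$ is $\tau[\Lambda(N,b)+\Omega(Z^3_T,Z^1_T)]$. By (17), this proves (19).

Finally, integrate (19) in $x$. We have $\int K\cdot N_x=-\int(Z^1_TK)\cdot N$, and $\int\delta\le\varepsilon_k$ by (14). The estimate follows. ∎

### Compactness and separation

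Smooth curves are dense in $\mathcal C$, also in the planar case: inscribe polygons, round the corners, and rescale. Let $\gamma_n$ be smooth, with $\gamma_n\to\gamma_\infty\in\mathcal C$ in $H^1$. Then $\Delta_n\to\Delta_\infty$ locally uniformly.

Let $\mathcal K$ be the set of all closed unit-speed curves of length one whose function $\Delta$ is one of the $\Delta_n$, $n\le\infty$. This set is closed in $H^1$. By (13) it consists of reduced curves.

Choose a sequence $k\to\infty$, restricted as above, with $\varepsilon_k(\Delta_\infty)\to0$. Choose $n_k$ so that $\sup_{n\ge n_k}\varepsilon_k(\Delta_n)\to0$.

By (14) and (5), a tangent belonging to $\Delta_n$, $n\ge n_k$, lies within $o(1)$ in $L^2$ of a $2|k|$-Lipschitz unit field. Each of the finitely many remaining $\Delta_n$ has its own such sequence of $k$. Hence the tangents of the curves in $\mathcal K$ form a compact subset of $L^2$.

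**Lemma 7.** Let $\alpha_n,\tilde\alpha_n\in\mathcal K$, with $\alpha_n(0)=0$. If $\mathcal F(\alpha_n)-\mathcal F(\tilde\alpha_n)\to0$ for every test functional, then $\operatorname{dist}(\alpha_n,\tilde\alpha_n)\to0$.

*Proof.* First let $\gamma,\tilde\gamma$ be distinct points of $\mathcal C$. Consider the full lift $\mathbf Y=(\gamma,(M(\cdot,\lambda))_{\lambda\in\mathbb Q})$. By Lemma 3, the point $\mathbf Y(x)$ determines the curve $\gamma(x+\cdot)$. So the two lifts have disjoint compact images.

For the same reason, there is a well-defined continuous function on their union that equals $(\gamma(x+h)-\gamma(x))/h$ at $\mathbf Y(x)$ and vanishes on the second image. Approximate it uniformly by an admissible $X$, using the Stone–Weierstrass theorem. For small $h$, this gives a test functional with $\mathcal F(\gamma)$ close to $1$ and $\mathcal F(\tilde\gamma)$ close to $0$.

Now pass to a subsequence with $\alpha_n\to\gamma$. Some test functional is nonzero at $\gamma$. Since its $X$ has compact support, the curves $\tilde\alpha_n$ stay bounded. Every limit point of $\tilde\alpha_n$ has the same test functionals as $\gamma$, and so is a shift of $\gamma$. ∎

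### Conclusion

All our maps commute with translations of space, so the normalization in Lemma 7 is harmless. Since $\mathcal G$ is bounded, Lemmas 6 and 7 give
$$\operatorname{dist}(\Phi_s\gamma,\gamma)\to0\quad\text{as }s\to0,\text{ uniformly over smooth }\gamma\in\mathcal K.\tag{20}$$

Let $\mathcal K_k$ consist of the smooth curves with $\Delta\in\{\Delta_n:n\ge n_k\}$. It is invariant under $\Phi$ and $B_k$. In what follows, $o(\cdot)$ refers to $k\to\infty$, uniformly on $\mathcal K_k$.

By (15), $\operatorname{dist}(B_k\gamma,\gamma)\lesssim\ell+\varepsilon_k$. Together with Lemma 6 and (20), this gives
$$\mathcal F(\Phi_{-\tau}B_k\gamma)-\mathcal F(\gamma)=\tau\mathcal G(\gamma)-\int_{-\tau}^0\mathcal G(\Phi_sB_k\gamma)\,ds+o(\tau)=o(\tau).$$

Fix $t_0>0$, and iterate this $r\le t_0/|\tau|$ times. By Lemma 5, $(\Phi_{-\tau}B_k)^r=B_k^r\Phi_{-r\tau}$. Lemma 7 therefore gives
$$\operatorname{dist}(B_k^r\Phi_{-r\tau}\gamma,\gamma)=o(1),$$
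uniformly in $r$.

Let $|t|\le t_0$ with $t/\tau\ge0$. Take $r=\lfloor t/\tau\rfloor$ and $\gamma=\Phi_{r\tau}\gamma_n$. For fixed $k$ there are finitely many values of $r$, and $B_k^r\gamma_n\to B^r_k\gamma_\infty$ for each. Using (20) once more,
$$\lim_{k\to\infty}\limsup_{n\to\infty}\,\sup_t\operatorname{dist}\big(\Phi_t\gamma_n,B_k^{\lfloor t/\tau\rfloor}\gamma_\infty\big)=0.$$

Thus $\Phi_t\gamma_n$ is Cauchy, uniformly in $t$. Its limit lies in $\mathcal K$ and is given by
$$\Phi_t\gamma_\infty=\lim_{k\to\infty}B_k^{\lfloor t/\tau\rfloor}\gamma_\infty.\tag{21}$$
The limit does not depend on the approximating sequence. The other sign of $t$ follows from the symmetry $\gamma(t,x)\mapsto\gamma(-t,-x)$. Joint continuity and the group law follow by density. ∎

**Remark 8.** The binormal flow has no continuous extension to a segment traversed back and forth, even if non-reduced curves are allowed as values.

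Suppose it had one. By symmetry, the trace of the evolution would be invariant under rotations about the segment. A connected invariant set of finite length is a circle or lies on the axis. For small $t$, continuity forces it to lie on the axis. Then $\oint X(\gamma)\cdot d\gamma=0$ for all $X$ and all small $t$. The first identity of Lemma 6, in integrated form, forces $\mathcal G=0$ at $t=0$. But $\mathcal G$ is $-2$ times the increment of the axial component of $\operatorname{curl}X$ along the segment, which need not vanish.

## 6. Proof of Theorem D

Consider a closed polygon with $n$ equal sides, tangents $T_r$ and turning angles $\alpha_r$. Based at a vertex, $e^{i\lambda/2}M$ is the ordered product of the matrices $\Pi_{-T_r}+e^{i\lambda/n}\Pi_{T_r}$. Hence, uniformly in $\operatorname{Re}\lambda$,
$$|2e^{i\lambda/2}\Delta(\lambda)|\longrightarrow\prod_r\cos(\alpha_r/2)\qquad\text{as }\operatorname{Im}\lambda\to\infty.\tag{22}$$
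For $\gamma_0$ the limit is $\cos^m(\pi/m)>0$. So $\varepsilon_k\to0$ as $\operatorname{Im}k\to\infty$, and we may use (21) along the ray $\arg k=\pi/4$.

Let $\mathcal I$ be the set of closed unit-speed curves with the same $\Delta$ as $\gamma_0$. By §5, their tangents form a compact subset of $L^2$. Fix $\mu\in\mathbb R$.

**Step 1: changing $k$ shifts the parameter.** For curves in $\mathcal I$ and large $\operatorname{Im}\lambda$, the contraction $e^{i\lambda/2}M$ has uniformly separated eigenvalues, by (22). So the spectral projection $Q(x,\lambda)$ onto the decaying Floquet line is holomorphic and uniformly bounded.

The range of $Q$ has direction $N$. Its kernel has a direction $N'$ with $\|T+N'\|_2=\varepsilon_\lambda$, by the proof of (14). Since $Q\Pi_N=\Pi_N$ and $Q\Pi_{N'}=0$, we obtain $\|Q-\Pi_T\|_2\lesssim\varepsilon_\lambda$.

Cauchy's estimate on the disc of radius $|k|/2$ about $k$ now gives
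$$\|N_{k-\mu}-N_k\|_2\lesssim\|Q(k-\mu)-Q(k)\|_2=o(|k|^{-1}).$$
Also $\ell(k-\mu)-\ell(k)=2\mu\tau+O(|k|^{-3})$. Consequently, in $L^2$ and uniformly on $\mathcal I$,
$$B_{k-\mu}\gamma=B_k\gamma+2\mu\tau T+o(\tau)=(B_k\gamma)(\cdot+2\mu\tau)+o(\tau).$$
The second equality uses the compactness of the tangents and $\|\tilde T-T\|_2\le2\varepsilon_k$.

The maps $A=B_{k-\mu}$ and $A':\gamma\mapsto(B_k\gamma)(\cdot+2\mu\tau)$ preserve $\mathcal I$ and commute. So $A^r\gamma_0-A'^r\gamma_0$ is a sum of $r$ differences $A\gamma-A'\gamma$ with $\gamma\in\mathcal I$. For $r=\lfloor t/\tau\rfloor$ this gives
$$\big\|B_{k-\mu}^r\gamma_0-(B_k^r\gamma_0)(\cdot+2\mu t)\big\|_2\to0.\tag{23}$$
By compactness, the convergence also holds in $H^1$.

**Step 2: Galilean symmetry.** Define $T^\mu$ by
$$\underline{T^\mu}=U^{-1}\underline TU,\qquad U(x)=\Psi(x,0;\mu).$$
A fundamental matrix for $T^\mu$ is $U^{-1}\Psi(x,0;\lambda+\mu)$.

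Let $\mu\in2\pi m\mathbb Z$, and put a vertex of $\gamma_0$ at $x=0$. For $\gamma_0$, the matrix $U$ equals $\pm I$ at each vertex and commutes with $\underline{T_0}$ on each side. Therefore $T_0^\mu=T_0$ and $\Delta(\mu)=\pm1$. By unitarity, $M(x,\mu)=\pm I$ throughout $\mathcal I$. So $T^\mu$ is periodic for every curve in $\mathcal I$.

Write $\cong$ for equality up to a constant rotation, and let $B_k$ act on periodic tangents through (15). The matrix $D$ of Lemma 5 satisfies
$$D(\mu)^{-1}D(\lambda+\mu)=\Big(1-\frac\lambda{k-\mu}\Big)\Pi_N+\Big(1-\frac\lambda{\bar k-\mu}\Big)\Pi_{-N}.$$
After conjugation by $U^{-1}$, this is the corresponding matrix for $T^\mu$ at the parameter $k-\mu$. Since $D(\mu)$ is a scalar multiple of a unitary matrix, it follows that $(B_kT)^\mu\cong B_{k-\mu}(T^\mu)$. Iterating,
$$(B_k^rT_0)^\mu\cong B^r_{k-\mu}T_0.$$

Along a subsequence, $B_k^rT_0$ converges in $L^2$. By (21), its limit $T$ is the tangent of a representative of $\Phi_t\gamma_0$. By (23) and the rotational symmetry of $\gamma_0$,
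$$T^\mu\cong T(\cdot+2\mu t)\quad(\mu\in2\pi m\mathbb Z),\qquad T(\cdot+1/m)\cong T.\tag{24}$$

**Step 3: rigidity.** Take $\mu=2\pi mq$. Then $2\mu t=p/m$, so $T^\mu\cong T$. Hence, for some constant $U_0\in SU(2)$, the matrix $UU_0=z_0I+i\underline z$ commutes with $\underline T$. The equation $U_x=\frac{i\mu}2\underline TU$ becomes
$$z\times T=0,\qquad z_x=\tfrac\mu2z_0T,\qquad(z_0)_x=-\tfrac\mu2T\cdot z,\qquad z_0^2+|z|^2=1.$$

On a component of $\{z\ne0\}$, the vector $z_x$ is parallel to $z$. So $z/|z|$ is constant, and the corresponding arc lies in a line. For such an arc,
$$\Psi=\exp\big(\tfrac{i\lambda}2\,\underline{\gamma(y)-\gamma(x)}\big),$$
so $\rho(x,y)=|\gamma(y)-\gamma(x)|$. The curve is reduced, and Lemma 3 shows that $T$ is constant on the component.

There $|z|=|\sin(\mu(x-x_0)/2)|$. Thus every component has length $2\pi/\mu=1/(mq)$. The set $\{z=0\}$ contains no interval, because $|z_x|=\mu/2$ almost everywhere on it. So the components are adjacent. The curve is therefore a polygon with vertices on a coset of $\frac1{mq}\mathbb Z$.

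The transformation $T\mapsto T^\mu$ preserves the position and the angle of each corner of a polygon. Apply (24) with $\mu=2\pi m$. It shows that the turning angles are invariant under the shifts $p/(mq)$ and $q/(mq)$. Since $p$ and $q$ are coprime, all the angles equal one number $\alpha$.

Finally, $\Delta$ is conserved, so (22) gives $\cos^{mq}(\alpha/2)=\cos^m(\pi/m)$. In particular $0<\alpha<\pi$, and all $mq$ vertices are genuine corners. ∎

For the physical and numerical background of Theorem D, see [7].
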